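\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\bbt}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\bN}{\mathbf N}
\newcommand{\pa}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Vanishing dissipation limit to curved contact discontinuities]
{Vanishing dissipation limit to curved contact discontinuities for the three-dimensional compressible Navier-Stokes-Fourier equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We justify the vanishing dissipation limit of the three-dimensional compressible Navier-Stokes-Fourier equations to entropy waves, that is, to contact discontinuities across which the velocity and the pressure are continuous. The wave has arbitrary strength, its front may be curved and accelerated, and no analyticity is assumed. The stability of the limit is decided by the jump of the normal derivative of the pressure. If this jump is positive (the Taylor sign condition) or identically zero, we construct smooth viscous solutions on the whole time interval of the wave. They converge at the rate $\sqrt\ep$ outside a thermal layer, where $\ep$ is the size of the dissipation, and they are stable under all smooth perturbations of size $\ep^4$ in $H^4$. If the jump is negative at one point, then for every $N$ some perturbation of size $\ep^N$ grows to size one in $H^4$ within a time $O(\ep^{1/4}|\ln\ep|)$. The proof combines an expansion of infinite order in Lagrangian variables with a weighted energy estimate for the layer, which gives the correct leading growth rate for both signs in the presence of heat conduction.
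\end{abstract}

\maketitle

\section{Introduction}

An ideal polytropic gas with small viscosity and heat conductivity is governed by the Navier-Stokes-Fourier system
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p=\ep\dv\bS,\\
(\rho E)_t+\dv(\rho Eu+pu)=\ep\dv(\kappa\nabla\theta+\bS u),
\end{cases}
\end{equation}
which we pose for $t\ge0$ and $x\in\bbt^3$. The unknowns are the density $\rho>0$, the velocity $u\in\mathbb R^3$ and the temperature $\theta>0$. With the gas constant normalized to one,
\[
p=\rho\theta,\qquad E=\frac{\theta}{\gamma-1}+\frac{|u|^2}2,\qquad
\bS=\mu\big(\nabla u+(\nabla u)^\top\big)+\lambda\dv u\,\mathbb I .
\]
The constants $\gamma>1$, $\mu>0$, $\kappa>0$ and $\lambda\ge-2\mu/3$ are fixed, and $\ep>0$ tends to zero.

For $\ep=0$, \eqref{NS} is the full Euler system, whose basic waves are shocks, rarefaction waves and contact discontinuities. A contact discontinuity is a vortex sheet if the tangential velocity jumps, and an entropy wave otherwise. In three dimensions vortex sheets are violently unstable \cite{FM}, so entropy waves are the contact discontinuities for which a stable vanishing dissipation limit can be expected. For the inviscid problem, Wang, Zhang and Zhao \cite{WZZ} proved {\it a priori} estimates for entropy waves under the Taylor sign condition. The opposite sign is that of the Rayleigh-Taylor instability; see \cite{GT}.

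In one dimension, the viscous contact wave and the limit towards a contact discontinuity have been studied in depth; see \cite{HMX,Ma1,Ma2,VW}. In several dimensions, the limit is known for curved shocks under an Evans function condition \cite{GMWZ} and for planar rarefaction waves \cite{LWW}. For contact discontinuities, Kang, Vasseur and Wang \cite{KVW} proved the uniqueness of the planar wave in a class of limits of weak solutions. Faile, Lacroix-Violet and Vasseur \cite{FLV} treated this question for more general entropy waves with constant pressure and velocity. The large-time stability of weak planar viscous contact waves was established in \cite{DHLX,HLWX}; see also \cite{LL}. From the estimates of \cite{HLWX}, Gong, He, Liu and Wang \cite{GHLW} recently obtained the vanishing dissipation limit of strong solutions to a weak planar contact discontinuity in $\mathbb R^3$.

To our knowledge, the limiting pressure and velocity are constant in all the existing multi-dimensional results on this limit for entropy waves. The front then has no acceleration, and the Taylor sign plays no role. Our purpose is to treat curved and accelerated fronts of arbitrary strength.

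The main new difficulty is buoyancy. Heat conduction spreads the front into a layer of width $\sqrt\ep$, where the entropy gradient has size $\ep^{-1/2}$. The usual relative entropy estimate therefore allows errors to grow like $\exp(Ct/\sqrt\ep)$. Part of this loss is real, since the entropy gradient and the pressure gradient together produce a frequency, or a growth rate, of size $\ep^{-1/4}$. We give the entropy perturbation a weight that cancels this coupling when the Taylor sign condition holds. The resulting energy is modeled on the classical energy of a stratified atmosphere \cite{Eck}.

This energy does not symmetrize the heat conduction, and we repair the defect by a cross term between the velocity and the temperature gradient. An entropy weight and a cross term of this kind were used by Huang, Li, Wu and Xu \cite{HLWX} for weak planar waves. There the weight makes the coupling small. For an accelerated front no weight can make both coupling terms small, and they have to cancel each other.

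Our estimate loses a fixed power of $\ep$, which we compensate by constructing a very accurate profile. We use matched expansions as in \cite{GX,GMWZ}. The outer terms solve linearized Euler equations with the dissipation as a source, like the hyperbolic waves of \cite{HWY,LWW}. Here they are subject to transmission conditions on a characteristic surface, and the Taylor sign condition enters a second time in solving for them.

We now describe the waves precisely. An {\it entropy wave} on $[0,T]$ consists of a smooth family of closed embedded surfaces $\Gamma(t)\subset\bbt^3$ and a solution $(\bar\rho,\bar u,\bar\theta)$ of the Euler system off $\Gamma(t)$. The solution is $C^\infty$, with $\bar\rho,\bar\theta>0$, up to the front from each side. The front moves with $\bar u$, and
\begin{equation}\label{RH}
[\bar u]=0,\qquad[\bar p]=0,\qquad[\bar\rho]<0\qquad\text{on }\Gamma(t).
\end{equation}
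Here $[F]=F_+-F_-$, the side $+$ is that of the lighter gas, and $n$ denotes the unit normal pointing into it.

The derivative $\bar D=\pa_t+\bar u\cdot\nabla$ is tangent to the front. Hence $\nabla\bar p/\bar\rho=-\bar D\bar u$ is continuous across it, and so is the tangential gradient of $\bar p$. Since $[\bar\rho]\ne0$, this tangential gradient vanishes. Thus, with $g=-\bar D\bar u\cdot n$,
\begin{equation}\label{grav}
\nabla\bar p_\pm=\bar\rho_\pm\,g\,n,\qquad[\pa_n\bar p]=g[\bar\rho]\qquad\text{on }\Gamma(t).
\end{equation}
Our stability hypothesis is the following.
\begin{itemize}
\item[(T)] On each connected component of the space-time front, either $[\pa_n\bar p]>0$ everywhere or $[\pa_n\bar p]\equiv0$.
\end{itemize}
We describe the state of the gas by
\[
U=(P,u,s),\qquad P=\gamma^{-1}\ln p,\qquad s=P-\ln\rho,
\]
which is an invertible linear function of $(\ln\rho,u,\ln\theta)$. We prove two theorems.

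\begin{theorem}\label{thm1}
Let $(\bar\rho,\bar u,\bar\theta)$ be an entropy wave on $[0,T]$ satisfying {\rm(T)}. There are constants $\ep_0,c,C>0$ such that, for $0<\ep\le\ep_0$, the system \eqref{NS} has a smooth solution $U^\ep$ on $[0,T]\times\bbt^3$ with
\begin{equation}\label{rate}
\begin{aligned}
|u^\ep-\bar u|+|p^\ep-\bar p|&\le C\sqrt\ep,\\
|\rho^\ep-\bar\rho|+|\theta^\ep-\bar\theta|&\le C\sqrt\ep+C\exp\Big(-\frac{c\operatorname{dist}(x,\Gamma(t))}{\sqrt\ep}\Big).
\end{aligned}
\end{equation}
Moreover, every smooth initial state $\tilde U_0$ with $\|\tilde U_0-U^\ep(0)\|_{H^4}\le\ep^4$ generates a smooth solution $\tilde U$ on $[0,T]$, and
\begin{equation}\label{stab}
\sup_{0\le t\le T}\Big(\ep^{2}\|\tilde U-U^\ep\|_{L^\infty}+\ep^{9/2}\|\tilde U-U^\ep\|_{H^4}\Big)\le C\|\tilde U_0-U^\ep(0)\|_{H^4}.
\end{equation}
In particular, all these solutions satisfy \eqref{rate}.
\end{theorem}

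\begin{theorem}\label{thm2}
Let $(\bar\rho,\bar u,\bar\theta)$ be an entropy wave with $[\pa_n\bar p]<0$ at some point of $\Gamma(0)$. There is a family of smooth initial states $U_0^\ep$ with the following property. For all integers $N,m\ge4$ there are $\ep_0,C_0>0$ such that, for $0<\ep\le\ep_0$ and $T_\ep=C_0\ep^{1/4}|\ln\ep|$:
\begin{itemize}
\item[(i)] the solution $U^\ep$ of \eqref{NS} with data $U^\ep_0$ is smooth on $[0,T_\ep]$ and satisfies \eqref{rate} there;
\item[(ii)] there are $t_\ep\le T_\ep$ and a smooth solution $\tilde U$ of \eqref{NS} on $[0,t_\ep]$ with
\[
\|(\tilde U-U^\ep)(0)\|_{H^m}\le\ep^N,\qquad\|(\tilde U-U^\ep)(t_\ep)\|_{H^4}=1 .
\]
\end{itemize}
\end{theorem}

\begin{remark}
By \eqref{grav} the pressure is constant on each component of $\Gamma(t)$, so entropy waves form a special class of Euler flows. The class contains all piecewise smooth flows with planar or spherical symmetry whose only singularity is a contact discontinuity without slip. It also contains density jumps of any shape with constant $\bar p$ and $\bar u$; these satisfy (T). Both signs occur for the rotating column
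\[
\bar u=\Omega(\varrho)(-x_2,x_1,0),\qquad\bar p'(\varrho)=\bar\rho(\varrho)\,\varrho\,\Omega(\varrho)^2,\qquad\varrho=|(x_1,x_2)|,
\]
where $\Omega$ has small support and $\bar\rho$ jumps at a radius at which $\Omega\neq0$. Theorem \ref{thm1} applies if the heavier gas is outside, and Theorem \ref{thm2} if it is inside.
\end{remark}

\begin{remark}
The data in the two theorems come from the same construction and contain a prepared layer of width $\sqrt\ep$. Theorem \ref{thm2} shows that, for the wrong sign, \eqref{stab} fails whatever power of $\ep$ is allowed as a loss. It does not assert that convergence to the Euler flow fails. We do not treat a nonnegative jump $[\pa_n\bar p]$ that vanishes on only part of a component.
\end{remark}

Section 2 constructs the solution profile and the weights. In Section 3 we derive the perturbation system, state the uniform estimates and deduce both theorems from them. These estimates are proved in Section 4.

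Throughout, $\delta=\sqrt\ep$, $\|\cdot\|$ is the $L^2$ norm, and
\[
\|W\|_{m,\ep}^2=\sum_{|\alpha|\le m}\ep^{2|\alpha|}\|\pa_x^\alpha W\|^2 .
\]
The constants $c,C>0$ are independent of $\ep$, and $A\asymp B$ means $cB\le A\le CB$. A function is $O(\ep^\infty)$ if it and all its spatial derivatives are uniformly $O(\ep^j)$ for every $j$. A function is {\it flat} on a set if it vanishes there to infinite order.

\section{Construction of the Solution Profile and the Weights}

Put $D=\pa_t+u\cdot\nabla$, $L=\mu\Delta+(\mu+\lambda)\nabla\dv$ and $\kappa_*=(\gamma-1)\kappa/\gamma$. Since $\rho=e^{P-s}$ and $\theta=e^{s+(\gamma-1)P}$, for smooth solutions \eqref{NS} is equivalent to
\begin{equation}\label{PS}
\begin{gathered}
DP+\dv u=\ep H,\qquad Du+\gamma\theta\nabla P=\ep\rho^{-1}Lu,\qquad Ds=\ep H,\\
H=\frac{\kappa_*}{p}\Delta\theta+\frac{\gamma-1}{\gamma p}\,\bS:\nabla u .
\end{gathered}
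\end{equation}
In this section we solve \eqref{PS} up to an error $O(\ep^\infty)$.

\subsection{Lagrangian variables and matched expansions}

Near $\Gamma_0=\Gamma(0)$ write $y=(\omega,r)$, where $\omega\in\Gamma_0$ and $r$ is the signed distance, positive on the side $+$. Choose a homeomorphism $\Xi$ of $\bbt^3$ that is the identity outside this collar and has the form $(\omega,\Xi_3(\omega,r))$ inside it. We take $\Xi_3$ smooth for $\pm r\ge0$, with $\Xi_3(\omega,0)=0$ and $\pa_r\Xi_3>0$. We also require that the pull-back $\mathfrak m(y)\,dy$ of $\bar\rho(0,x)\,dx$ be equal to $d\omega\,dr$ for $|r|\le r_0$, with $r_0$ small. This only prescribes $\Xi_3$ near $r=0$, by an ordinary differential equation. Then $\mathfrak m$ is smooth and positive on $\bbt^3$.

Let $X^0(t,y)$ be the trajectory of $\bar u$ starting at $\Xi(y)$, and let $p^0,s^0$ be the values of $\bar p,\bar s$ along it. These functions are {\it piecewise smooth}, meaning smooth up to $\Gamma_0$ from each side. The function $s^0$ does not depend on $t$.

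For unknowns $(X,p,s)(t,y)$, set
\[
J=\mathfrak m\,e^sp^{-1/\gamma},\qquad\nabla_x=J^{-1}\operatorname{cof}(\nabla X)\nabla_y,\qquad u=X_t,\qquad\theta=e^sp^{1-1/\gamma}.
\]
The Lagrangian form of \eqref{PS} is
\begin{equation}\label{Lag}
\det\nabla X=J,\qquad\mathfrak mX_{tt}+J\nabla_xp=\ep J\dv_x\bS,\qquad s_t=\ep H .
\end{equation}
For $|r|\le r_0$ we use oriented charts $(\omega_1,\omega_2,r)$ with $d\omega=d\omega_1d\omega_2$, in which $\mathfrak m=1$. Let $\pa_i=\pa_{\omega_i}$ for $i=1,2$, with summation over repeated indices, and put
\[
\bN=\pa_1X\times\pa_2X,\qquad B_1=\pa_2X\times\pa_rX,\qquad B_2=\pa_rX\times\pa_1X .
\]
Then $\nabla_x=J^{-1}(\bN\pa_r+B_i\pa_i)$. By the Piola identity, \eqref{Lag} becomes
\begin{gather}
\bN\cdot\pa_rX=J,\label{La}\\
\mathcal M:=X_{tt}+\bN\pa_rp+B_i\pa_ip-\ep\pa_r(\bS\bN)-\ep\pa_i(\bS B_i)=0,\label{Lb}\\
s_t=\frac{\ep\kappa_*}{pJ}\big\{\pa_r(\bN\cdot\nabla_x\theta)+\pa_i(B_i\cdot\nabla_x\theta)\big\}+\ep\frac{\gamma-1}{\gamma p}\,\bS:\nabla_xu .\label{Lc}
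\end{gather}

We look for an outer and an inner formal solution,
\[
\sum_{k\ge0}\delta^k(X^k,p^k,s^k)(t,y),\qquad\sum_{k\ge0}\delta^k(\hat X^k,\hat p^k,\hat s^k)(t,\omega,z),\quad z=\frac r\delta .
\]
The outer terms are piecewise smooth, and $\hat X^0,\hat p^0$ are the traces of $X^0,p^0$ on $\Gamma_0$. A superscript $k$ on $\bN,B_i,J,\theta,\mathcal M$ or $\nabla_xu$ denotes the coefficient of $\delta^k$ in the inner expansion. By \eqref{grav},
\begin{equation}\label{lead}
\bN^0=|\bN^0|n,\qquad\pa_i\hat p^0=0,\qquad\hat X^0_{tt}=-gn .
\end{equation}

Let $\mathcal P$ be the algebra of smooth functions of $(t,\omega,z)$ which, as $z\to\pm\infty$, differ from polynomials in $z$ by functions that decrease rapidly with all their derivatives. The polynomials have smooth coefficients in $(t,\omega)$, and we call them the polynomial parts. The {\it matching condition} requires, for $F=X,p,s$, that $\hat F^k\in\mathcal P$ have the polynomial parts
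\begin{equation}\label{match}
F^k_\pm=\sum_{j=0}^k\frac{z^j}{j!}\,\pa_r^jF^{k-j}(t,\omega,0\pm).
\end{equation}

Taking polynomial parts commutes with all the operations in \eqref{La}--\eqref{Lc}, and so does the Taylor re-expansion \eqref{match}. In particular, if the outer equations hold through order $\delta^k$ up to errors flat on $\Gamma_0$, then the polynomials \eqref{match} satisfy the inner equations through order $\delta^k$. We refer to this fact as {\it consistency}.

\subsection{The thermal layer}

At order zero, \eqref{Lc} is a nonlinear heat equation with the parameter $\omega$. We solve it with data that have exponential tails:
\begin{equation}\label{heat}
\hat s^0_t=\kappa_*|\bN^0|^2(\hat p^0)^{1/\gamma}e^{-\hat s^0}\hat s^0_{zz},\qquad
\hat s^0|_{t=0}=s^0_-+\frac{[s^0]}{1+e^{-z}} .
\end{equation}
Note that $[s^0]>0$ by \eqref{RH}.

\begin{lemma}\label{lem-heat}
The problem \eqref{heat} has a smooth solution on $[0,T]$ with limits $s^0_\pm$ as $z\to\pm\infty$. The function $f=\hat s^0_z$ satisfies $f\asymp e^{-|z|}$ and $|\pa^\alpha_{t,\omega,z}f|\le C_\alpha f$.
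\end{lemma}

\begin{proof}
By the maximum principle $s_-^0\le\hat s^0\le s^0_+$, so the equation is uniformly parabolic. The classical theory in one space variable \cite{LSU} gives a solution on $[0,T]$ with all derivatives bounded, including those in the parameter.

The function $f\cosh z$ solves a linear homogeneous uniformly parabolic equation whose coefficients are bounded with all their derivatives. Its initial value lies between two positive constants and has bounded derivatives. These properties persist on $[0,T]$, by the maximum principle and the linear estimates. Finally, $\hat s^0_t=O(e^{-|z|})$, so the limits at infinity do not change in time.
\end{proof}

\subsection{The linearized transmission problem}

Let $k\ge1$, and call a quantity {\it known} if it is determined by terms already constructed. The outer entropy equation gives $s^k_t$ as a known function, and we take $s^k(0)=0$. Regard $\xi=X^k$ and $\pi=p^k-\xi\cdot\nabla\bar p$ as functions of $x=X^0(t,y)$. The other outer equations of order $k$ read
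\begin{equation}\label{out}
\begin{gathered}
\bar\rho\bar D^2\xi+\nabla\pi+(\nabla^2\bar p)\xi+(\dv\xi)\nabla\bar p=\text{known},\\
\pi+\xi\cdot\nabla\bar p+\gamma\bar p\dv\xi=\text{known}.
\end{gathered}
\end{equation}
The matching will prescribe $[\bN^0\cdot X^k]$ and $[p^k]$.

Put $\mathsf F=\nabla X^0$ and $\zeta=(\det\mathsf F)\mathsf F^{-1}\xi$. Then $\dv_y\zeta=\det\mathsf F\,\dv_x\xi$, and the normal component of $\zeta$ on $\Gamma_0$ is $\zeta_r=\bN^0\cdot\xi$. Multiply the first equation of \eqref{out} by $\mathsf F^\top$, and use the second to eliminate $\dv\xi$ from it. In the variable $y$ we obtain
\begin{equation}\label{TP}
\begin{cases}
G\zeta_{tt}+\nabla\pi+A_1\zeta_t+A_2\zeta+A_3\pi=F_1,\\
\pi+A_4\cdot\zeta+d\dv\zeta=F_2,\\
[\zeta_r]=g_1,\quad[\pi]+\tau(\zeta_r)_+=g_2\quad\text{on }\Gamma_0 .
\end{cases}
\end{equation}
All coefficients are piecewise smooth, $G=\bar\rho\,\mathsf F^\top\mathsf F/\det\mathsf F$ is positive definite, and $d=\gamma\bar p/\det\mathsf F>0$. By \eqref{grav}, $\tau=[\pa_n\bar p]/|\bN^0|$. No initial data are prescribed.

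\begin{lemma}\label{lem-TP}
Let $F_1,F_2$ be piecewise smooth and $g_1,g_2$ smooth. Under {\rm(T)}, the problem \eqref{TP} has a piecewise smooth solution on $[0,T]$. Without {\rm(T)}, it has a piecewise smooth solution up to an error in the first equation that is flat on $\Gamma_0$ and at $t=0$.
\end{lemma}

\begin{proof}
{\it Step 1: reduction.} Near $\Gamma_0$ the equations have the following structure.
\begin{itemize}
\item[(S)] The normal component of the first equation and the second equation express $\pa_r\pi$ and $\pa_r\zeta_r$ through $(\zeta,\pi)$ and their derivatives in $(t,\omega)$. The tangential components of the first equation form a linear system of ordinary differential equations in $t$ for the tangential part $\zeta_{\rm tan}$. Its source involves only $F_1$, $(\zeta_r,\pi)$ and their derivatives in $(t,\omega)$.
\end{itemize}
Choose traces of $(\zeta_r,\pi)$ on the two sides that satisfy the jump conditions. By (S) we can solve recursively for all Taylor coefficients in $r$. Borel's lemma then gives a pair that satisfies the jump conditions exactly, and the equations up to errors flat on $\Gamma_0$. A flat change of $\pi$ makes the second equation exact. Subtracting this pair, we may assume that $F_2=g_1=g_2=0$ and that $F_1$ is flat on $\Gamma_0$. Thus
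\[
\pi=\pi(\zeta):=-A_4\cdot\zeta-d\dv\zeta .
\]

With zero initial data, the first equation now determines a formal Taylor series for $\zeta$ in $t$, whose coefficients are flat on $\Gamma_0$. Its Borel sum is flat on $\Gamma_0$ as well, and so it satisfies the jump conditions. This proves the second assertion.

{\it Step 2: existence under {\rm(T)}.} Extend the coefficients to $t\in[-1,T]$, preserving the positivity of $G,d$ and the positivity or vanishing of $\tau$. Extend $F_1$ so that it vanishes near $t=-1$. Let $\mathcal V$ be the Hilbert space of fields $\zeta\in L^2(\bbt^3)$ with $\dv\zeta\in L^2(\bbt^3)$ whose normal trace belongs to $L^2$ on the components of $\Gamma_0$ where $\tau>0$. The weak form of \eqref{TP} is
\begin{equation}\label{weak}
(G\zeta_{tt},\zeta')+\mathfrak a(\zeta,\zeta')+\big(A_1\zeta_t+A_2\zeta+(A_3+d^{-1}A_4)\pi(\zeta),\zeta'\big)=\langle F_1,\zeta'\rangle
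\end{equation}
for $\zeta'\in\mathcal V$, where
\[
\mathfrak a(\zeta,\zeta')=\int_{\bbt^3}d^{-1}\pi(\zeta)\pi(\zeta')\,dy+\int_{\Gamma_0}\tau\zeta_r\zeta_r'\,d\omega .
\]
The form $\mathfrak a$ is symmetric and smooth in $t$. By (T), $\mathfrak a(\zeta,\zeta)+\|\zeta\|^2\asymp\|\zeta\|_{\mathcal V}^2$. Testing with $\zeta_t$ gives
\[
\frac d{dt}\Big\{(G\zeta_t,\zeta_t)+\mathfrak a(\zeta,\zeta)+\|\zeta\|^2-2\langle F_1,\zeta\rangle\Big\}
\le C\big(\|\zeta_t\|^2+\|\zeta\|_{\mathcal V}^2+\|\pa_tF_1\|^2_{\mathcal V'}\big).
\]
The same argument applies after any number of differentiations in $t$, when the terms containing derivatives of $\mathfrak a$ are treated like $F_1$. By Galerkin's method, every $F_1\in C^\infty([-1,T];\mathcal V')$ vanishing near $t=-1$ therefore has a unique solution $\zeta\in C^\infty([-1,T];\mathcal V)$ vanishing near $t=-1$. Each time derivative of $\zeta$ is bounded by finitely many time derivatives of $F_1$.

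{\it Step 3: regularity.} If the coefficients and the source in \eqref{weak} depend smoothly on parameters, so does the solution. Indeed, the difference quotients solve \eqref{weak} with sources in $C^\infty([-1,T];\mathcal V')$, and Step 2 applies repeatedly.

Let $\Phi$ be a composition of flows of smooth vector fields tangent to $\Gamma_0$. The map $\zeta\mapsto(\det\nabla\Phi)(\nabla\Phi)^{-1}\zeta\circ\Phi$ preserves $\mathcal V$. It transforms \eqref{weak} into a problem of the same form that depends smoothly on the flow times. Differentiating in these times shows that $\zeta$ and $\pi$ are smooth off $\Gamma_0$, and that all their derivatives in $(t,\omega)$ belong to $L^2$ near $\Gamma_0$.

Let $\mathcal H^l$ be the set of functions with $\pa_r^j\pa^\alpha_{t,\omega}F\in L^2$ on each side, for $j\le l$ and all $\alpha$. We have shown that $(\zeta,\pi)\in\mathcal H^0$. If $(\zeta,\pi)\in\mathcal H^l$, then (S) gives first $(\zeta_r,\pi)\in\mathcal H^{l+1}$ and then $\zeta_{\rm tan}\in\mathcal H^{l+1}$. Hence the solution is piecewise smooth. The condition $[\zeta_r]=0$ follows from $\dv\zeta\in L^2$, and the other jump condition follows from \eqref{weak} by integration by parts.
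\end{proof}

\subsection{The terms of higher order}

\begin{lemma}\label{lem-exp}
There are matched outer and inner series that solve the inner equations at every order. They solve the outer equations at every order, exactly under {\rm(T)}, and in general up to errors flat on $\Gamma_0$ and at $t=0$. Moreover, $\hat p^1_z=g/|\bN^0|$.
\end{lemma}

\begin{proof}
We argue by induction on $k\ge1$. Assume that the terms of order at most $k-1$ are constructed and matched, and that:
\begin{itemize}
\item the outer equations and the inner equation \eqref{Lc} hold through order $k-1$;
\item the inner equations \eqref{La} and \eqref{Lb} hold through order $k-2$;
\item $\pa_i\hat X^0\cdot\mathcal M^{k-1}=0$ for $i=1,2$.
\end{itemize}
For $k=1$ this follows from Lemma \ref{lem-heat} and \eqref{lead}, since $\mathcal M^0=-gn+\bN^0\hat p^1_z$. This formula also gives the value of $\hat p^1_z$.

{\it Step 1: pressure and normal displacement.} The coefficient $\bN^j$ involves only $\hat X^l$ with $l\le j$. The coefficients $B_i^j$ and $(\nabla_xu)^j$ involve only $\hat X^l$ with $l\le j+1$, and $\hat p^l,\hat s^l$ with $l\le j$. Since $\pa_i\hat p^0=0$, the equations $\mathcal M^{k-1}=0$ and \eqref{La} at order $k-1$ reduce to
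\[
\pa_z\hat p^k=\text{known},\qquad\pa_z(\bN^0\cdot\hat X^k)=\text{known}.
\]
They determine $\hat p^k$ and $\bN^0\cdot\hat X^k$ in $\mathcal P$, each up to a function of $(t,\omega)$.

By consistency, the polynomial parts of the two right sides are $\pa_zp^k_\pm$ and $\pa_z(\bN^0\cdot X^k_\pm)$, which do not depend on $(X^k,p^k)$. Thus only the constant terms in \eqref{match} remain to be matched. This can be done at both ends precisely when $[p^k]$ and $[\bN^0\cdot X^k]$ are equal to certain known smooth functions.

{\it Step 2: outer terms.} We determine $(X^k,p^k,s^k)$ with these jumps by Lemma \ref{lem-TP}. We then fix the two free functions of Step 1 by matching.

{\it Step 3: tangential displacement.} Put $v_i=\pa_i\hat X^0\cdot\hat X^k$. Since $\mathcal M^j=0$ for $j<k$, the quantity $\pa_i\hat X^0\cdot\mathcal M^k$ is the coefficient of $\delta^k$ in
\[
\pa_iX\cdot\mathcal M=\pa_iX\cdot X_{tt}+(\bN\cdot\pa_rX)\pa_ip-\delta\,\pa_iX\cdot\pa_z(\bS\bN)-\delta^2\pa_iX\cdot\pa_j(\bS B_j).
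\]
At this order the second and fourth terms are known. The only tangential derivative of $\hat X^k$ occurs in the first term. By \eqref{lead} it appears as
\[
\pa_i\hat X^k\cdot\hat X^0_{tt}=-g\,\pa_i(n\cdot\hat X^k)+g\,\pa_in\cdot\hat X^k ,
\]
so it falls on the known normal component. In the third term, $\hat X^k$ enters only through
\[
(\nabla_xu)^{k-1}=\frac1{J^0}\big(\hat X^k_{zt}\otimes\bN^0+\pa_j\hat X^0_t\otimes B_j^{k-1}\big)+\text{known}.
\]
Here $B_j^{k-1}$ is affine in $\hat X^k_z$, with a linear part independent of $z$. The stress associated with a velocity gradient $Y\otimes\bN^0$, applied to $\bN^0$, has the same tangential part as $\mu|\bN^0|^2Y$. The equations $\pa_i\hat X^0\cdot\mathcal M^k=0$ therefore take the form
\begin{equation}\label{tang}
v_{tt}-\pa_z\Big(\frac{\mu|\bN^0|^2}{J^0}v_{zt}\Big)=\pa_z(C_1v_z)+C_2v_t+C_3v+F .
\end{equation}
The source $F\in\mathcal P$ is known, and the matrices $C_j\in\mathcal P$ are bounded with all their derivatives. This is an equation for the one-form $v_i\,d\omega_i$, with $\omega$ as a parameter.

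Subtract from $v$ its prescribed polynomial parts, cut off to $\pm z\ge1$. By consistency the difference solves \eqref{tang} with a rapidly decreasing source, and we solve for it with zero initial data. For such a source one has, with norms on $\mathbb R$,
\[
\frac d{dt}\big(\|v_t\|^2+\|v\|_{H^1}^2\big)+c\|v_{zt}\|^2\le C\big(\|v_t\|^2+\|v\|_{H^1}^2+\|F\|^2\big).
\]
The same estimate, with lower order terms, holds after differentiation and multiplication by powers of $z$. It yields a smooth rapidly decreasing solution. Thus $\hat X^k$ is determined and matched.

{\it Step 4: entropy.} In the inner form of \eqref{Lc}, every occurrence of $B_i$ or $\nabla_xu$ carries a factor $\delta$. At order $k$ the only unknown is therefore $\hat s^k$. It solves the linearization of the equation in \eqref{heat}, with a known source in $\mathcal P$. We subtract the polynomial parts and solve as in Step 3. This completes the induction.
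\end{proof}

\subsection{The solution profile}

By Borel's lemma, choose functions asymptotic, with all derivatives, to the outer series, and to the inner series in $|z|\le2\delta^{-1/2}$. The latter is possible because the $k$-th inner term is $O((1+|z|)^k)$. By \eqref{match}, the two sums differ by $O(\ep^\infty)$ for $\delta^{1/2}\le|r|\le2\delta^{1/2}$. We join them there with a cut-off function of $r/\delta^{1/2}$, and obtain smooth functions $(X^a,p^a,s^a)$.

Let $I=[0,T]$ under (T), and $I=[0,\delta^{1/3}]$ otherwise. By Lemma \ref{lem-exp}, \eqref{Lag} holds on $I$ up to errors that are $O(\ep^\infty)$ together with their time derivatives. In particular $\det\nabla X^a\ge c$. Since $X^a(t,\cdot)$ is uniformly close to the homeomorphism $X^0(t,\cdot)$, it is a covering of degree one, hence a diffeomorphism. We define the solution profile by
\[
U^a(t,X^a(t,y))=(\gamma^{-1}\ln p^a,X^a_t,s^a)(t,y).
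\]
From now on $\omega$, $r$ and $z=r/\delta$ are regarded as functions of $(t,x)$ through $X^a$. Put
\[
b(t,\omega)=\frac g{\gamma\hat p^0|\bN^0|}.
\]
By \eqref{RH} and \eqref{grav}, $b$ has the sign of $-[\pa_n\bar p]$.

\begin{lemma}\label{lem-prof}
On $I$, the function $U=U^a$ solves \eqref{PS} with a residual $O(\ep^\infty)$, satisfies the estimates \eqref{rate}, and obeys
\begin{equation}\label{H1}
|U|\le C,\qquad|\pa_x^\alpha s|+|\pa_x^\alpha\nabla P|+|\pa_x^\alpha\nabla u|\le C_\alpha\delta^{-|\alpha|}\quad\text{for all }\alpha .
\end{equation}
For $|r|\le r_0$ one has
\begin{equation}\label{grad}
\begin{aligned}
\nabla P&=b\nabla r+O(\delta+|r|),&\nabla s&=\delta^{-1}f\nabla r+O(1),\\
\nabla r&=\bN^0/J^0+O(\delta+|r|),\qquad&\theta&=\theta^0+O(\delta+|r|).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The functions $\hat X^0,\hat p^0$ do not depend on $z$, and the polynomial parts of order $k$ have degree at most $k$. Hence $\nabla_yX^a$, its inverse, $\nabla_yp^a$ and $s^a$ remain bounded after any number of derivatives $\pa_t$ and $\delta\nabla_y$. This gives \eqref{H1} and the bound on the residual. The formulas \eqref{grad} are the leading terms of the expansions; for the first one we use $\pa_i\hat p^0=0$ and $\hat p^1_z=g/|\bN^0|$.

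By matching, $X^a-X^0$, $X^a_t-X^0_t$ and $p^a-p^0$ are $O(\delta)$, while $s^a-s^0=O(\delta+e^{-|r|/\delta})$. The map $X^0(t,\cdot)$ is bi-Lipschitz, $\bar u$ and $\bar p$ are Lipschitz, and $\bar s$ is Lipschitz on each side. The points $X^a(t,y)$ and $X^0(t,y)$ can be separated by the front only within a distance $O(\delta)$ of it. These facts imply \eqref{rate}.
\end{proof}

\subsection{The weights}

We call $U$ a {\it background} if it satisfies \eqref{H1} and solves \eqref{PS} with a residual $\mathcal R=O(\ep^\infty)$, possibly zero. By the equations, $\ep H$ and $DU$ are then bounded together with their derivatives $(\delta\nabla)^\alpha$, and $\ep Lu=O(\delta)$. A smooth function $a(t,x)$ is an {\it admissible weight} for $U$ if
\begin{equation}\label{H2}
c\ep\le a\le\frac1{\gamma-1},\qquad|Da|+\delta|\nabla a|+\delta|\nabla P|\le Ca .
\end{equation}
Its growth rate is defined by
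\begin{equation}\label{Lam}
\Lambda(a)=\frac12\sup_{t,x}\sqrt{\frac{\gamma\theta}a}\,\big|\nabla P+a\nabla s\big| .
\end{equation}
In the situation of Theorem \ref{thm2} we also put
\begin{equation}\label{buoy}
\mathfrak n=\max_{\omega,z}\ \gamma\theta^0\Big|\frac{\bN^0}{J^0}\Big|^2bf\,\Big|_{t=0},\qquad\Lambda_0=\sqrt{\mathfrak n/\delta}.
\end{equation}
The maximum is attained and positive, since $b>0$ somewhere and $f\asymp e^{-|z|}$.

\begin{lemma}\label{lem-wt}
Let $U$ be a background on a subinterval of $I$ with $U-U^a=O(\ep^\infty)$, and let $\ep$ be small.
\begin{itemize}
\item[(i)] Under {\rm(T)} there is an admissible weight with $\Lambda(a)\le C$.
\item[(ii)] In the situation of Theorem \ref{thm2}, for each $\eta>0$ there is an admissible weight with $\Lambda(a)\le(1+\eta)\Lambda_0$. It satisfies $a\ge c\delta$ everywhere, and $a\asymp\delta$ for bounded $z$.
\end{itemize}
\end{lemma}

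\begin{proof}
It suffices to consider $U=U^a$, for which $D$ is $\pa_t$ at fixed $y$. We define $a$ for $|r|\le r_0$. In each case $a\asymp1$ for $r_0/2\le|r|\le r_0$, and there we join it to a small constant by a fixed cut-off function of $r$. The required bounds are clear outside $|r|\le r_0/2$.

Near a component on which $b\equiv0$, take $a=c_0(\ep+r^2)$ with $c_0$ small. By \eqref{grad},
\[
|\nabla P|\le C\sqrt a,\qquad a|\nabla s|\le C\delta(1+z^2)e^{-|z|}+Ca\le C\sqrt a .
\]
Hence \eqref{H2} holds, and this component contributes $O(1)$ to \eqref{Lam}.

In the other cases take
\[
a=\frac{\delta\,b_\nu}{f+K\delta},\qquad b_\nu=\sqrt{b^2+\nu^2},
\]
with $K$ so large that $a\le1/(\gamma-1)$. We use $\nu=0$ in (i), near the components where $b<0$, and a small $\nu>0$ in (ii), near all components. Lemma \ref{lem-heat} gives
\[
a\asymp\min(1,\delta e^{|z|})\ge c(\delta+|r|),
\]
and it also gives \eqref{H2}. Since $af/\delta=b_\nu-Ka$, we obtain from \eqref{grad}
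\[
\nabla P+a\nabla s=(b+b_\nu)\nabla r+O(a).
\]
In (i) the first term on the right vanishes, so $\Lambda(a)\le C$. In (ii), put $b^+=\max(b,0)$. Then $0\le b+b_\nu\le\min(2b_\nu,2b^++\nu)$, and so
\[
\frac{(b+b_\nu)^2}a\le(4b^++2\nu)\Big(\frac f\delta+K\Big).
\]
By \eqref{grad} and $t\le\delta^{1/3}$, it follows that $\delta\Lambda(a)^2\le\mathfrak n+C\nu+o(1)$ as $\ep\to0$, with $C$ independent of $\nu$. It remains to choose $\nu$ small.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We use the classical local theory for fixed $\ep$ \cite{MN,Kaw}: smooth initial data generate a unique smooth solution of \eqref{PS}, which can be continued as long as its $H^4$ norm stays bounded. The linearized system is likewise solvable for smooth data.

\subsection{Reformulation and uniform estimates}

Let $U$ be a background on $[0,T_*]$, where $T_*\le T$, and let $\tilde U$ solve \eqref{PS}. Put
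\[
W=\tilde U-U=(q,w,\sigma),\qquad\vartheta=\sigma+(\gamma-1)q,\qquad\varphi=\theta\vartheta .
\]
Thus $\varphi$ is the linearized perturbation of the temperature. The symbols $D,\rho,p,\theta,\bS,H$ now refer to $U$. The linearization $\mathcal LW=0$ of \eqref{PS} reads
\begin{equation}\label{lin}
\begin{cases}
Dq+\dv w+w\cdot\nabla P-h=0,\\
Dw+\gamma\theta\nabla q+\gamma\varphi\nabla P+w\cdot\nabla u+\ep(q-\sigma)\rho^{-1}Lu-\ep\rho^{-1}Lw=0,\\
D\sigma+w\cdot\nabla s-h=0,
\end{cases}
\end{equation}
where
\begin{equation}\label{h}
h=\frac{\ep\kappa_*}p\Delta\varphi+\frac{2\ep(\gamma-1)}{\gamma p}\bS:\nabla w-\gamma\ep Hq=\frac{\ep\kappa_*}p\Delta\varphi+O(\ep|\nabla w|+|q|).
\end{equation}
The full perturbation system is $\mathcal LW=Q(W)-\mathcal R$. If $|W|+\ep|\nabla W|\le1$, Taylor's formula and \eqref{H1} give
\begin{equation}\label{Q}
|Q|+\ep|\nabla Q|\le C\big(|W|+\ep|\nabla W|\big)\big(|W|+|\nabla W|+\ep|\nabla^2W|\big)+C\ep^2|W||\nabla^3W| .
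\end{equation}
No factor $\delta^{-1}$ appears here, because $\nabla s$ enters the inviscid part of \eqref{PS} only through the bilinear term $u\cdot\nabla s$.

Let $\mathcal S(t,t')$ be the solution operator of \eqref{lin}. Given an admissible weight, define at each time
\begin{equation}\label{norm}
\tn W^2=\|(q,w)\|^2+\int a\sigma^2\,dx+\ep^2\|\nabla W\|^2 .
\end{equation}
By \eqref{H2}, $c\delta\|W\|\le\tn W\le C\|W\|_{1,\ep}$. The next two propositions are proved in Section 4.

\begin{proposition}[Uniform linear estimate]\label{prop1}
Let $a$ be an admissible weight for a background $U$, and let $0<\eta<1$. For small $\ep$, smooth $W$ and $0\le t'\le t\le T_*$,
\[
\tn{\mathcal S(t,t')W}\le C_\eta\exp\big\{\big((1+\eta)\Lambda(a)+C_\eta\big)(t-t')\big\}\tn W .
\]
\end{proposition}

\begin{proposition}[Uniform derivative estimate]\label{prop2}
Let $m\ge4$ and let $\ep$ be small. Suppose that a smooth solution of $\mathcal LW=Q(W)-\mathcal R$ satisfies the {\it a priori} assumption
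\begin{equation}\label{PA}
\sup_{[0,t]}\|W\|_{m,\ep}\le\ep^2 .
\end{equation}
Then
\[
\|W(t)\|_{m,\ep}\le C\|W(0)\|_{m,\ep}+C\sup_{[0,t]}\big(\|W\|+\ep\|\mathcal R\|_{m,\ep}\big).
\]
\end{proposition}

Together they give the following existence statement.

\begin{lemma}\label{lem-ex}
Let $m\ge4$. Suppose that $\mathcal K=\mathcal K(\ep)\ge1$ satisfies
\[
\|\mathcal S(t,t')F\|\le\mathcal K\|F\|_{1,\ep}\qquad(0\le t'\le t\le T_*).
\]
Let $W(0)$ be smooth, and put $\iota=\|W(0)\|_{m,\ep}+\sup_{[0,T_*]}\|\mathcal R\|_{m,\ep}$. If $\mathcal K^2\iota\le C\ep^3$ and $\ep$ is small, then $\tilde U$ exists on $[0,T_*]$ and $\|W\|_{m,\ep}\le C\mathcal K\iota$ there.
\end{lemma}

\begin{proof}
The scaled Sobolev inequality is
\begin{equation}\label{Sob}
\ep^j\|\nabla^jW\|_{L^\infty}\le C\ep^{-3/2}\|W\|_{4,\ep},\qquad j\le2 .
\end{equation}
Under \eqref{PA}, it follows from \eqref{Q} that $\|Q\|_{1,\ep}\le C\ep^{-5/2}\|W\|_{m,\ep}^2$. Let $M(t)=\sup_{[0,t]}\|W\|_{m,\ep}$. Duhamel's formula and Proposition \ref{prop2} give
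\[
M(t)\le C_*\mathcal K\big(\iota+\ep^{-5/2}M(t)^2\big),\qquad C_*\ge1.
\]
We have $\mathcal K^2\ep^{-5/2}\iota\to0$ and $\mathcal K\iota=o(\ep^2)$. A continuity argument therefore gives $M\le2C_*\mathcal K\iota$ and closes \eqref{PA}. The solution continues to $T_*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

First take $U=U^a$ and $W(0)=0$. By Lemma \ref{lem-wt}(i) and Proposition \ref{prop1}, we may take $\mathcal K=C\ep^{-1/2}$ on $[0,T]$. Lemma \ref{lem-ex}, applied for each $m$, gives a smooth solution $U^\ep=U^a+O(\ep^\infty)$ on $[0,T]$. It satisfies \eqref{rate} by Lemma \ref{lem-prof}.

Next take $U=U^\ep$. This is a background with $\mathcal R=0$, and Lemma \ref{lem-wt}(i) applies to it. If $\|W(0)\|_{H^4}\le\ep^4$, then Lemma \ref{lem-ex} with $m=4$ gives a solution on $[0,T]$ with
\[
\|W(t)\|_{4,\ep}\le C\ep^{-1/2}\|W(0)\|_{H^4}.
\]
Together with \eqref{Sob}, this is \eqref{stab}. \qed

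\subsection{Proof of Theorem \ref{thm2}}

Let $U_0^\ep=U^a(0)$ and $\beta=\ep^{N+m}$, and define $T_\ep$ by $\beta e^{\Lambda_0T_\ep}=\delta$. Then $T_\ep$ is a constant multiple of $\ep^{1/4}|\ln\ep|$, and $T_\ep\le\delta^{1/3}$ for small $\ep$. Put $\eta=1/(64(N+m))$, so that
\begin{equation}\label{eta}
e^{\eta\Lambda_0T_\ep}\le\delta^{-1/32}.
\end{equation}
Apply Lemma \ref{lem-wt}(ii) and Proposition \ref{prop1} with $\eta/3$ in place of $\eta$. For $U=U^a$ we obtain a weight $a\ge c\delta$ such that
\begin{equation}\label{up}
\tn{\mathcal S(t,t')W}\le Ce^{(1+\eta)\Lambda_0(t-t')}\tn W,\qquad0\le t'\le t\le T_\ep .
\end{equation}
Thus $\mathcal K$ is bounded by a power of $1/\ep$. Lemma \ref{lem-ex} gives $U^\ep=U^a+O(\ep^\infty)$ on $[0,T_\ep]$, which proves (i). From now on the background is $U=U^\ep$, for which \eqref{up} holds too.

To prove (ii) we use a localized short wave, as in \cite{LH}, and follow it over a logarithmic time, as in \cite{Gre}.

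{\it Step 1: a growing wave packet.} Let $(\omega_*,z_*)$ realize the maximum in \eqref{buoy}. Put
\[
x_*(t)=X^a(t,\omega_*,\delta z_*),\qquad x'=x-x_*(t),\qquad\ell=\delta^{9/8},\qquad R=\delta^{17/16}.
\]
By \eqref{H1} and \eqref{grad}, for $|x'|\le R$ and $t\le T_\ep$ we have $a\asymp\delta$ and
\begin{equation}\label{frozen}
(\theta,\nabla P,\delta\nabla s)=(\theta_*,P_*n_*,s_*n_*)+O(\delta^{1/16}).
\end{equation}
Here $n_*$ is the normal to $\Gamma_0$ at $\omega_*$, and the constants $\theta_*,P_*,s_*$ satisfy $\gamma\theta_*P_*s_*=\mathfrak n$.

Choose a unit vector $e\perp n_*$ and a nonzero smooth function $\chi$ supported in the unit ball. Define $V=(0,w_V,\sigma_V)$ by
\begin{gather*}
Z=R^{-3/2}\,\ell\,\chi(x'/R)\sin(e\cdot x'/\ell),\qquad\sigma_V=-\frac{s_*}{\delta\Lambda_0}\pa_eZ,\\
w_V=n_*\pa_eZ-e\,\pa_{n_*}Z+\frac{\ep\kappa_*}p\nabla(\theta\sigma_V).
\end{gather*}

In the following pointwise bounds we omit the common factor $R^{-3/2}$. A spatial derivative costs at most a factor $\ell^{-1}$. On functions of $x'$ the operator $D$ equals $(u-\dot x_*)\cdot\nabla$, so it costs at most $R/\ell=\delta^{-1/16}$. We have $\sigma_V=O(\delta^{-1/2})$, the last term of $w_V$ is $O(\delta^{3/8})$, and
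\begin{equation}\label{wV}
w_V=n_*\pa_eZ+O(\delta^{1/16}).
\end{equation}

Insert $e^{\Lambda_0t}V$ into \eqref{lin} and divide by $e^{\Lambda_0t}$. The first two terms of $w_V$ form a divergence-free field, and the divergence of the third cancels the principal part of $h$. The first equation therefore has an error $O(1)$. In the other two equations, \eqref{frozen}, \eqref{wV} and $\delta\Lambda_0^2=\mathfrak n$ give
\[
\Lambda_0w_V+\gamma\theta\sigma_V\nabla P=O(\delta^{1/16-1/2}),\qquad\Lambda_0\sigma_V+w_V\cdot\nabla s=O(\delta^{1/16-1}).
\]
Since $\ep\ell^{-2}=\delta^{-1/4}$, the remaining terms of these equations are $O(\delta^{-1/4})$ and $O(\delta^{-3/4})$, respectively. Now use $\sqrt a\asymp\delta^{1/2}$ and $\ep/\ell\le\delta^{1/2}$, and integrate over $|x'|\le R$. We obtain
\begin{equation}\label{res}
\tn V\le C_1,\qquad\tn{\mathcal L(e^{\Lambda_0t}V)}\le C\delta^{1/16}\Lambda_0e^{\Lambda_0t}.
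\end{equation}
Also $\|V(0)\|_{H^m}\le C\delta^{-1/2}\ell^{-m}\le\ep^{-m}$ for small $\ep$.

{\it Step 2: the nonlinear solution.} Let $\tilde U(0)=U_0^\ep+\beta V(0)$, so that $\|W(0)\|_{H^m}\le\ep^N$. Suppose that $\|W\|_{H^4}$ does not reach the value $1$ by the time $T_\ep$. Then $\tilde U$ exists on $[0,T_\ep]$, with $\|W\|_{H^4}\le1$.

Consider an initial time interval on which
\begin{equation}\label{boot}
\tn{W(t)}\le2C_1\beta e^{\Lambda_0t}.
\end{equation}
Since $a\ge c\delta$, we have $\|W\|_{1,\ep}\le C\delta^{-1/2}\tn W\le C\delta^{1/2}$. By interpolation,
\[
\|W\|_{W^{2,\infty}}\le C\|W\|^{1/8}\|W\|_{H^4}^{7/8}\le C\delta^{1/16}.
\]
From \eqref{Q} and the embedding $H^1\subset L^4$ we get
\[
\tn Q\le C\delta^{1/16}\|W\|_{1,\ep}+C\ep^2\|W\|_{H^1}\|W\|_{H^4}\le C\delta^{1/16}\Lambda_0\tn W .
\]
Duhamel's formula, together with \eqref{up}, \eqref{res} and \eqref{eta}, now yields
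\[
\tn{W-\beta e^{\Lambda_0t}V}\le C\beta\delta^{1/16}\Lambda_0t\,e^{(1+\eta)\Lambda_0t}\le C\delta^{1/32}|\ln\delta|\,\beta e^{\Lambda_0t}.
\]
This improves \eqref{boot} for small $\ep$, so it holds up to $T_\ep$.

At that time $\|w-\delta n_*\pa_eZ\|=o(\delta)$ by \eqref{wV}. Since $\|\pa_eZ\|\asymp1$ and $\|Z\|\le C\ell$, we conclude that
\[
c\delta\le\int w\cdot n_*\,\pa_eZ\,dx\le\|\nabla w\|\,\|Z\|\le C\delta^{9/8}.
\]
This is false for small $\ep$. Hence $\|W(t_\ep)\|_{H^4}=1$ for some $t_\ep\le T_\ep$. \qed

\section{Proof of the Uniform Estimates in Propositions \ref{prop1} and \ref{prop2}}

Subsection 4.1 contains the weighted estimate of lowest order. Subsection 4.2 controls the first derivatives and completes the proof of Proposition \ref{prop1}. Proposition \ref{prop2} is proved in Subsection 4.3.

In the first two subsections $W$ is a smooth solution of \eqref{lin}, and
\[
\mathcal E=\tn W^2,\qquad\mathcal D=\ep\|\nabla w\|^2+\ep\int a|\nabla\varphi|^2 .
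\]
We write $\mathcal O$ for any quantity that is bounded in absolute value by $\nu\mathcal D+C_\nu\mathcal E$ for every $\nu>0$. Since $a\ge c\ep$ and $|\nabla\theta|\le C/\delta$,
\begin{equation}\label{aux}
\delta\|\sigma\|+\delta\|\varphi\|+\|\sqrt a\,\varphi\|+\ep\|\nabla\varphi\|\le C\mathcal E^{1/2}.
\end{equation}

\subsection{Weighted lower order estimates}

Let $\psi=1-(\gamma-1)a$, so that $0\le\psi\le1$. Define
\[
E_0=\frac12\int\big(\rho|w|^2+\gamma pq^2+\gamma pa\sigma^2\big),\qquad\mathcal I=\ep\kappa_*\int\frac\psi\theta\,w\cdot\nabla\varphi .
\]

\begin{lemma}\label{lem41}
One has
\[
\frac d{dt}(E_0-\mathcal I)+c\mathcal D\le2\Lambda(a)E_0+C\ep^3\|\nabla^2\varphi\|^2+C\mathcal E .
\]
\end{lemma}

\begin{proof}
Multiply the equations \eqref{lin} by $\gamma pq$, $\rho w$ and $\gamma pa\sigma$, and integrate. The acoustic terms combine into $\gamma\int p\dv(qw)=O(\mathcal E)$. The derivatives of the coefficients of $E_0$ contribute $O(\mathcal E)$, since $|Da|\le Ca$. The term with $\ep Lu=O(\delta)$ is $O(\mathcal E)$ by \eqref{aux}. Using \eqref{h} and $\mu+\lambda>0$, we find
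\begin{equation}\label{e1}
\frac{dE_0}{dt}+\mu\ep\|\nabla w\|^2\le-\gamma\int p\,\sigma w\cdot(\nabla P+a\nabla s)+\gamma\kappa_*\ep\int(q+a\sigma)\Delta\varphi+\mathcal O .
\end{equation}
The first term on the right is at most $2\Lambda(a)E_0$, because
\[
\gamma p|\sigma||w|\le\frac12\sqrt{\frac{\gamma\theta}a}\,\big(\rho|w|^2+\gamma pa\sigma^2\big).
\]

In the second term, write $q+a\sigma=\psi q+a\varphi/\theta$ and integrate by parts. Since $|\nabla\psi|+|\nabla(a/\theta)|\le Ca/\delta$, the derivatives of the coefficients contribute at most
\[
C\delta\int a(|q|+|\varphi|)|\nabla\varphi|=\mathcal O .
\]
Therefore
\begin{equation}\label{e2}
\frac{dE_0}{dt}+c\mathcal D\le2\Lambda(a)E_0-\gamma\kappa_*\ep\int\psi\nabla q\cdot\nabla\varphi+\mathcal O .
\end{equation}
The remaining integral is not controlled by $\mathcal D$, and we cancel it with $d\mathcal I/dt$.

Since $D(\psi/\theta)$ and $\nabla u$ are bounded, \eqref{aux} gives
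\[
\frac{d\mathcal I}{dt}=\ep\kappa_*\int\frac\psi\theta Dw\cdot\nabla\varphi-\ep\kappa_*\int\dv\Big(\frac\psi\theta w\Big)D\varphi+O(\mathcal E).
\]
By the second equation of \eqref{lin},
\[
\theta^{-1}Dw=-\gamma\nabla q+\ep p^{-1}Lw+O\big(|\varphi||\nabla P|+|w|+\delta|q|+\delta|\sigma|\big).
\]
By \eqref{H2}, $\ep|\varphi||\nabla P||\nabla\varphi|\le C\delta a|\varphi||\nabla\varphi|$. In view of \eqref{aux}, all the error terms in the last formula thus contribute $\mathcal O$. Hence
\begin{equation}\label{e3}
\frac d{dt}(E_0-\mathcal I)+c\mathcal D\le2\Lambda(a)E_0+\kappa_*(I_1+I_2)+\mathcal O,
\end{equation}
where
\[
I_1=-\ep^2\int\frac\psi pLw\cdot\nabla\varphi,\qquad I_2=\ep\int\dv\Big(\frac\psi\theta w\Big)D\varphi .
\]
One integration by parts gives
\[
|I_1|\le C\delta\|\nabla w\|\big(\ep^{3/2}\|\nabla^2\varphi\|+\ep\|\nabla\varphi\|\big).
\]
For $I_2$, the first and third equations of \eqref{lin} and \eqref{h} give
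\begin{align*}
\delta D\varphi&=-(\gamma-1)\delta\theta\dv w+O\big(\ep^{3/2}|\Delta\varphi|+\ep|\nabla w|+|w|+|q|+\delta|\varphi|\big),\\
\delta\dv(\psi w/\theta)&=\delta\psi\theta^{-1}\dv w+O(|w|).
\end{align*}
The product of the two leading terms is nonpositive, because $\psi\ge0$. With \eqref{aux} we obtain
\[
I_1+I_2\le C\ep^{3/2}\|\nabla^2\varphi\|\big(\delta\|\nabla w\|+\|w\|\big)+\mathcal O .
\]
Inserting this into \eqref{e3} and applying Young's inequality proves the lemma.
\end{proof}

\subsection{Estimates of the first derivatives}

For the derivatives we use the symmetrizer given by the physical entropy. Put
\[
E_1=\frac{\ep^2}2\int\Big(\rho|\nabla w|^2+\gamma p|\nabla q|^2+\frac{\gamma p}{\gamma-1}|\nabla\sigma|^2\Big)+\frac\ep2\int\sigma^2 .
\]

\begin{lemma}\label{lem42}
One has $\dfrac{dE_1}{dt}+c\ep^3\|\nabla^2\varphi\|^2\le\mathcal O$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ denote any function with $\|\mathcal G\|\le C\mathcal E^{1/2}$, and let $\pa=\pa_{x_j}$. Differentiating \eqref{lin} and using \eqref{H1} and \eqref{aux}, we get
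\begin{align*}
\ep(D\pa q+\dv\pa w-\pa h)&=\mathcal G,\\
\ep\big(D\pa w+\gamma\theta\nabla\pa q-\ep\pa(\rho^{-1}Lw)\big)&=\mathcal G+O(\delta|\nabla q|),\\
\ep(D\pa\sigma-\pa h)&=\mathcal G+O(\delta|\nabla w|).
\end{align*}
Multiply these equations by $\ep\gamma p\pa q$, $\ep\rho\pa w$ and $\ep\gamma p\pa\sigma/(\gamma-1)$, sum over $j$ and integrate. The right sides contribute at most
\[
C\mathcal E+C\delta\|\nabla w\|\cdot\ep\|\nabla(q,\sigma)\|=\mathcal O .
\]
The acoustic terms are $O(\mathcal E)$ as before. The viscous term contributes at most
\[
-\mu\ep^3\|\nabla^2w\|^2+C\ep^{5/2}\|\nabla w\|\|\nabla^2w\|\le C\mathcal E .
\]
The terms containing $h$ add up to
\[
\frac{\gamma\ep^2}{\gamma-1}\int p\nabla\vartheta\cdot\nabla h=-\frac\gamma{\gamma-1}\int\ep^{3/2}\dv(p\nabla\vartheta)\cdot\delta h .
\]
Since $\vartheta=\varphi/\theta$, the bounds \eqref{H1}, \eqref{aux} and \eqref{h} give
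\[
\ep^{3/2}\dv(p\nabla\vartheta)=\ep^{3/2}\rho\Delta\varphi+\mathcal G,\qquad\delta h=\ep^{3/2}\kappa_*p^{-1}\Delta\varphi+\mathcal G .
\]
These terms are therefore at most $-c\ep^3\|\Delta\varphi\|^2+C\mathcal E$. Finally, the third equation of \eqref{lin} gives
\[
\frac d{dt}\frac\ep2\int\sigma^2=\int\delta\sigma\,(\delta h-\delta w\cdot\nabla s)+O(\mathcal E)\le C\mathcal E^{1/2}\ep^{3/2}\|\Delta\varphi\|+C\mathcal E .
\]
The lemma follows, since $\|\Delta\varphi\|=\|\nabla^2\varphi\|$ on the torus.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
We have $|\mathcal I|\le C\|w\|(E_1^{1/2}+\delta\|q\|)$. For $M$ large, depending on $\eta$, and for small $\ep$, the functional $\mathcal F=E_0-\mathcal I+ME_1$ therefore satisfies
\[
\mathcal F\asymp\mathcal E,\qquad E_0\le(1+\eta)\mathcal F .
\]
Increase $M$ so that $M$ times the dissipation in Lemma \ref{lem42} absorbs the term $C\ep^3\|\nabla^2\varphi\|^2$ in Lemma \ref{lem41}. Then choose $\nu$ in the definition of $\mathcal O$ so small that $M\nu\mathcal D$ is absorbed by $c\mathcal D$. We arrive at
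\[
\frac{d\mathcal F}{dt}\le2\Lambda(a)E_0+C_\eta\mathcal E\le2\big((1+\eta)\Lambda(a)+C_\eta\big)\mathcal F .
\]
Gronwall's inequality completes the proof.
\end{proof}

\subsection{Estimates of the higher derivatives}

Proposition \ref{prop2} is a nonlinear damping estimate of the type found in \cite{Kaw,Zum}. We include the proof because uniformity in $\ep$ is essential.

\begin{proof}[Proof of Proposition \ref{prop2}]
We work in the variables $(t/\ep,x/\ep)$, again denoted by $(t,x)$, and write $\|\cdot\|_j$ for the $H^j$ norm in these variables. The Sobolev, product and interpolation inequalities hold uniformly on the enlarged torus. The first time derivative of the background and all its spatial derivatives of positive order are now $O(\delta)$. The assumption \eqref{PA} becomes $\|W\|_m\le\delta$, and the residual becomes $\mathcal R'=\ep\mathcal R$.

The functions $\varrho=q-\sigma$ and $\vartheta$ are the exact perturbations of $\ln\rho$ and $\ln\theta$. With $\tilde D=\pa_t+\tilde u\cdot\nabla$, they satisfy
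\begin{equation}\label{sc}
\begin{cases}
\tilde D\varrho+\dv w=G_1+\mathcal R_1,\\
\tilde Dw+\tilde\theta\nabla(\varrho+\vartheta)=\tilde\rho^{-1}Lw+G_2+\mathcal R_2,\\
(\gamma-1)^{-1}\tilde D\vartheta+\dv w=\kappa\tilde\rho^{-1}\Delta\vartheta+G_3+\mathcal R_3 .
\end{cases}
\end{equation}
The $\mathcal R_j$ are fixed linear combinations of the components of $\mathcal R'$, and $G_1=-w\cdot\nabla\ln\rho$. The terms $G_2,G_3$ contain at most first derivatives of $W$ and vanish with $W$. Each of their summands either contains a derivative of the background or is at least quadratic in $(W,\nabla W)$. Hence
\[
\|G_1\|_m+\|(G_2,G_3)\|_{m-1}\le C\delta\|W\|_m .
\]
Since $m\ge4$, the first derivatives of $\tilde\rho,\tilde u,\tilde\theta$ in $(t,x)$ are $O(\delta)$ in $L^\infty$.

For $|\alpha|=m$, apply $\pa^\alpha$ to \eqref{sc} and multiply by $\pa^\alpha\varrho$, $\tilde\theta^{-1}\pa^\alpha w$ and $\pa^\alpha\vartheta$. The acoustic terms form a divergence. The commutators with the first order terms are bounded in $L^2$ by $C\delta\|W\|_m$, and those with the second order terms by $C\delta\|(w,\vartheta)\|_{m+1}$. We integrate by parts once in the terms with $G_2,G_3$. For
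\[
\mathcal A=\frac12\sum_{|\alpha|=m}\int\Big(|\pa^\alpha\varrho|^2+\frac{|\pa^\alpha w|^2}{\tilde\theta}+\frac{|\pa^\alpha\vartheta|^2}{\gamma-1}\Big)
\]
this gives
\begin{equation}\label{d1}
\frac{d\mathcal A}{dt}+c\|\nabla^{m+1}(w,\vartheta)\|^2\le C\delta\|W\|_m^2+C\|\mathcal R'\|_m\|W\|_m .
\end{equation}

Next let $\mathcal B=\sum_{|\alpha|=m-1}\int\pa^\alpha w\cdot\nabla\pa^\alpha\varrho$. Its derivative is
\[
\sum_{|\alpha|=m-1}\int\big(\pa^\alpha w_t\cdot\nabla\pa^\alpha\varrho-\dv\pa^\alpha w\,\pa^\alpha\varrho_t\big).
\]
We substitute the first two equations of \eqref{sc}. The term $\tilde\theta\nabla\varrho$ gives a dissipation for the density, and Young's inequality yields
\begin{equation}\label{d2}
\frac{d\mathcal B}{dt}+c\|\nabla^m\varrho\|^2\le C\|(w,\vartheta)\|_{m+1}^2+C\delta\|W\|_m^2+C\|\mathcal R'\|_m^2 .
\end{equation}

Put $\mathcal Y=\mathcal A+\nu\mathcal B$ with $\nu>0$ small and fixed. By interpolation,
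\[
c\|W\|_m^2-C\|W\|^2\le\mathcal Y\le C\|W\|_m^2 .
\]
For small $\ep$, \eqref{d1} and \eqref{d2} imply, again by interpolation,
\[
\frac{d\mathcal Y}{dt}+c\mathcal Y\le C\big(\|W\|^2+\|\mathcal R'\|_m^2\big).
\]
Integrating this inequality and returning to the original variables proves the proposition.
\end{proof}

\end{document}
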